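\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm, centering]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Opp}{\operatorname{Opp}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title[A characterization of affine buildings]
{Isotropic random walks and a characterization of affine buildings}
\author{Claude}
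\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to spherical harmonic analysis on affine buildings. Consider a locally finite
geodesic space whose distances are the lattice points of a pointed rational cone. If the composition of
isotropic transition kernels is always isotropic, then the cone is a Weyl chamber and the space is a
set of special vertices of a regular affine building. No group action, curvature condition or root system is assumed.
This extends Ivanov's classification of infinite distance-regular graphs to every rank.
\end{abstract}

\maketitle

\section{Introduction}
On a Riemannian symmetric space of non-compact type, the heat kernel $h_t(x,y)$ depends only on the vector
distance from $x$ to $y$, which is a point of a Weyl chamber. This is what makes sharp estimates such as those of
Anker and Ji \cite{AJ} possible. The same reduction is available for isotropic random walks on affine buildings.
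For walks of finite range, Trojan \cite{Tr} obtained uniform asymptotics of the heat kernel $p(n;x,y)$ and of the
Green function, and R\'emy and Trojan \cite{RT} deduced the Martin compactification. All these results are governed
by a root system $\Phi$ of rank $r$. For instance, $p(n;x,x)$ is asymptotic to a multiple of
$\varrho^n n^{-r/2-|\Phi^{++}|}$, where $\varrho$ is the spectral radius and $\Phi^{++}$ is the set of indivisible
positive roots.

The underlying harmonic analysis was created for $p$-adic groups by Satake \cite{Sa} and Macdonald \cite{Mac}. Later
Cartwright and M\l otkowski \cite{CM}, Cartwright \cite{Ca} and Parkinson \cite{P1,P2} showed that the group is not
needed. This matters because there are two-dimensional buildings which do not come from any algebraic group
\cite{Ro}. The theory now starts from a counting property: two isotropic steps, taken one after the other, form an
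isotropic step. It is natural to ask how far it extends. There might be further spaces with this property, whose
distances fill other cones and whose heat kernels obey other laws. In this paper we show that there are none.

Let us state the hypotheses. Let $P$ be a lattice of rank $r\geq 1$, equipped with a translation invariant total order
$\leq$. Let $\fa_+$ be a closed rational polyhedral cone with non-empty interior in $\fa=P\otimes\RR$, and put
$\Lambda=P\cap\fa_+$.

\begin{definition}
A set $X$ with a surjective map $\delta:X\times X\to\Lambda$ is an \emph{isotropic space over $\Lambda$} if the
following conditions hold.
\begin{enumerate}
\item[(I1)] We have $\delta(x,y)=0$ if and only if $x=y$. The vector $\delta(y,x)$ is a function $\lambda^*$ of
$\lambda=\delta(x,y)$. The spheres $V_\lambda(x)=\{y:\delta(x,y)=\lambda\}$ are finite.
\item[(I2)] The number $n_{\lambda\mu}^\nu$ of points $y$ with $\delta(x,y)=\lambda$ and $\delta(y,z)=\mu$ depends only
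on $\lambda$, $\mu$ and $\nu=\delta(x,z)$.
\item[(I3)] We have $\delta(x,z)\leq\delta(x,y)+\delta(y,z)$, and $n_{\lambda\mu}^{\lambda+\mu}>0$ for all
$\lambda,\mu\in\Lambda$.
\end{enumerate}
\end{definition}

Conditions (I1) and (I3) say that $\delta$ is a proper geodesic distance with vector values. Condition (I2) says that
the composition of two isotropic transition kernels of finite range is isotropic. The $n_{\lambda\mu}^\nu$ are called
the intersection numbers.

Let $\Phi\subset\fa^*$ be a root system, possibly reducible or non-reduced, with Weyl group $W$ and coroot lattice $Q$.
By an affine building of type $\Phi$ we mean a building, not necessarily thick, whose Coxeter group is
$W_a=W\ltimes Q$. Its apartments carry coordinates in $\fa$, unique up to $W_a$. It is regular if the number of chambers
on a panel depends only on the type of the panel. If $P$ lies between $Q$ and the coweight lattice, let $V_P$ be the set
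of vertices with coordinates in $P$. When $P$ is the coweight lattice, these are the good vertices. The vector distance
from $a$ to $b$ in an apartment is the dominant $W$-conjugate of $b-a$. Parkinson \cite{P1} proved that the good vertices
of an irreducible locally finite regular affine building satisfy (I1)--(I3), for any order refining the dominance order.
Our main result is the converse.

\begin{maintheorem}
\label{thm:A}
Let $(X,\delta)$ be an isotropic space over $\Lambda=P\cap\fa_+$, and suppose that $\fa_+$ contains no line. Then
$\fa_+$ is a closed Weyl chamber of a root system $\Phi$, and $P$ lies between the coroot and the coweight lattice of
$\Phi$. Moreover, there are a locally finite regular affine building of type $\Phi$ and a bijection $X\to V_P$ which
carries $\delta$ to the vector distance. The root system and the thickness parameters depend only on the intersection
numbers.
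\end{maintheorem}

Thus the root system in the heat kernel asymptotics is a consequence of isotropy. If the building is thick and
irreducible and $X$ is the set of its good vertices, the results of \cite{Tr} and \cite{RT} apply to $X$ as they stand.
It also follows that an association scheme with the intersection numbers of an affine building comes from an affine
building.

The case $\Lambda=\NN^r$, where $\NN=\{0,1,\ldots\}$, belongs to algebraic combinatorics. Let $A_\lambda$ be the
indicator kernel of the relation $\delta(x,y)=\lambda$. Following Bannai, Kurihara, Zhao and Zhu \cite{BKZZ}, who
consider finite schemes, a commutative association scheme with relations indexed by $\NN^r$ is called \emph{$r$-variate
$P$-polynomial} if each $A_\lambda$ is a polynomial in $A_{e_1},\ldots,A_{e_r}$ whose leading exponent for a fixed
monomial order is $\lambda$. The symmetric ones correspond to the $r$-distance-regular graphs of \cite{BCVZZ}.

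\begin{maintheorem}
\label{thm:B}
Every $r$-variate $P$-polynomial association scheme on the domain $\NN^r$ with finite valencies is the scheme of good
vertices of a locally finite regular affine building of dimension $r$.
\end{maintheorem}

The closest earlier result is the case $r=1$. It is due to Ivanov \cite{Iv}, see also \cite[Section 5.9]{BCN}, after
Macpherson \cite{Mp} had treated distance-transitive graphs. We use it in the proof.

\begin{theorem*}[Ivanov]
An infinite, connected, locally finite distance-regular graph is a tree of cliques. That is, there are integers
$q,t\geq1$ such that each vertex lies in $q+1$ maximal cliques, each maximal clique has $t+1$ vertices, and the incidence
graph of vertices and maximal cliques is a tree.
\end{theorem*}

In higher rank, the characterizations known to us start from geometric hypotheses. Charney and Lytchak \cite{CL} work
with CAT(0) complexes. Caprace and Monod \cite{CaMo}, and Monod \cite{Mo} for Gelfand pairs, work with groups acting on
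CAT(0) spaces. Abramenko, Parkinson and Van Maldeghem \cite{APV} determine which algebras of averaging operators on a
given building are commutative. Infinite commutative schemes and their random walks are studied by Voit \cite{Vo}. When
$X$ is itself a lattice, the appearance of a reflection group in Theorem \ref{thm:A} is akin to Reichstein's theorem on
multiplicative invariants \cite{Re}.

We now outline the proof. The basic difficulty is that (I2) controls only triples of points, and there are no
automorphisms with which to move larger configurations. A monotonicity argument shows that intervals are stable away from
the faces of $\fa_+$. This gives a maximal boundary and, for each facet of the cone, a transversal isotropic space over a
half-space. A priori such a space could be twisted, in the way the universal cover of $\mathrm{SL}_2(\RR)$ is twisted over
the hyperbolic plane. We exclude this by computing the Dirichlet energy of a harmonic function built from a Green
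potential (Theorem \ref{thm:tree}). Ivanov's theorem then provides a tree and a reflection for each facet, and the
reflections generate the Weyl group. Next we construct flats and glue them along half-apartments. The set $X$ records only
the special vertices, so we must still show that the gluing is consistent on alcoves. For this we let the finite Hecke
algebra act on functions on the boundary, and use the harmonic measure to prove that its kernels take only the values $0$
and $1$ (Theorem \ref{thm:hecke}).

Several of the objects we construct are modeled on known features of buildings. These are Tits' panel trees \cite{Ti}, the
sundial configuration of Bennett and Schwer \cite{BS}, the Gindikin--Karpelevich factorization \cite{Mac}, and the
recovery of a spherical building from its opposition relation \cite{AV}.

\subsection{Organization of the paper}
Section \ref{sec:2} contains the stability lemma and the definition of the boundary. In Section \ref{sec:3} we construct
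the panel trees and the root system. Flats and harmonic measures are studied in Section \ref{sec:4}. The building is
assembled in Section \ref{sec:5}, where Theorems \ref{thm:A} and \ref{thm:B} are proved.

\section{Combinatorial preliminaries}
\label{sec:2}
In this section $(X,\delta)$ is an isotropic space over $\Lambda$, and the cone is allowed to contain lines. The first
subsection extends to higher rank the monotonicity of the intersection array of a distance-regular graph. The second one
introduces the boundary.

\subsection{Intervals and their stability}
Let $\alpha_i$, $i\in I$, be the primitive elements of $\Hom(P,\ZZ)$ defining the facets of $\fa_+$, so that
$\Lambda=\{\lambda\in P:\alpha_i(\lambda)\geq0\text{ for all } i\in I\}$. We say that $\lambda$ is \emph{sufficiently deep}
if all $\alpha_i(\lambda)$ are sufficiently large. The monoid $\Lambda$ is finitely generated. By Dickson's lemma, every
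sequence in $\Lambda$ has a subsequence whose successive differences lie in $\Lambda$, and every $J\subseteq\Lambda$ with
$J+\Lambda\subseteq J$ is a finite union of sets $g+\Lambda$.

The \emph{interval} from $x$ to $z$ is
\[
[x,z]=\{y\in X:\delta(x,y)+\delta(y,z)=\delta(x,z)\}.
\]
By (I2) and (I3), every decomposition $\delta(x,z)=\lambda+\mu$ in $\Lambda$ is realized by a point of $[x,z]$. Likewise
every interval can be extended at either end by any element of $\Lambda$. Since $(x,y)\mapsto\delta(y,x)$ also satisfies
(I1)--(I3), each statement has a \emph{mirror} version in which the two ends of intervals are exchanged.

\begin{lemma}
\label{lem:stab}
Let $\beta\in\Lambda$.
\begin{enumerate}
\item[(i)] The vectors $\delta(x,y')-\delta(x,y)$, taken over all triples with $\delta(y,y')=\beta$, form a finite set.
\item[(ii)] There is a number $N(\beta)$ with the following property. Suppose that $\delta(y,y')=\beta$ and $x\in[x',y]$,
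and that $\alpha_j(\delta(x,y))\geq N(\beta)$ for every $j$ with $\alpha_j(\delta(x',x))>0$. Then $x\in[x',y']$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $x,y$ with $\delta(x,y)=\lambda$, list the vectors $\delta(x,y')-\delta(x,y)$, $y'\in V_\beta(y)$, as
$\mu_1^\beta(\lambda)\leq\mu_2^\beta(\lambda)\leq\cdots$. By (I2) the list depends only on $\lambda$. If $x\in[x',y]$ and
$\delta(x',x)=\kappa$, then
\begin{equation}
\label{eq:mono}
\delta(x',y')-\delta(x',y)\leq\delta(x,y')-\delta(x,y),
\end{equation}
with equality if and only if $x\in[x',y']$. Hence $\mu_l^\beta(\lambda+\kappa)\leq\mu_l^\beta(\lambda)$ for all
$\kappa\in\Lambda$.

Suppose that (i) fails. Then for some $l$ there are $\lambda_n$ such that the vectors $\mu_n=\mu_l^\beta(\lambda_n)$ are
pairwise distinct. Exchanging $y$ and $y'$ shows that $-\mu_n=\mu_{l'}^{\beta^*}(\lambda_n+\mu_n)$ for some $l'$. Pass to a
subsequence along which $l'$ is constant and the successive differences of both $(\lambda_n)$ and $(\lambda_n+\mu_n)$ lie
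in $\Lambda$. Then both $(\mu_n)$ and $(-\mu_n)$ are non-increasing, which is a contradiction.

By (i), there are only finitely many sets of the form $\{\lambda:\mu_l^\beta(\lambda)\leq\mu\}$. Each is a finite union of
sets $g+\Lambda$. Let $N(\beta)$ bound $\alpha_j(g)$ for all these $g$ and all $j$. If $\alpha_j(\lambda)\geq N(\beta)$
whenever $\alpha_j(\kappa)>0$, then $\lambda+\kappa\in g+\Lambda$ implies $\lambda\in g+\Lambda$. The lists for $\lambda$
and $\lambda+\kappa$ are therefore equal. Summing \eqref{eq:mono} over $y'$ shows that it is an equality for every $y'$.
\end{proof}

We enlarge $N(\beta)$ so that it serves for the mirror version too.

\begin{lemma}
\label{lem:comm}
The kernels $A_\lambda$, $\lambda\in\Lambda$, commute.
\end{lemma}

\begin{proof}
By (I2) they span an algebra. The list $(\mu_l^\beta(\lambda))_l$ is the same for all sufficiently deep $\lambda$. Hence,
for $A$ in this algebra,
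\[
S(A)=\sum_{y'}A(y,y')e^{\delta(x,y')-\delta(x,y)}\in\CC[P]
\]
does not depend on $x$ and $y$ once $\delta(x,y)$ is sufficiently deep. The formula shows that $S$ is multiplicative. The
largest exponent of $S(A_\beta)$ is $\beta$, so $S$ is injective.
\end{proof}

Fix a finite generating set $G$ of $\Lambda$, and $N_0\geq1$ with $N_0\geq N(\beta)$ for all $\beta\in G\cup G^*$. Call
$\lambda$ \emph{deep} if $\alpha_j(\lambda)\geq N_0$ for all $j$. Any two points $z,z'$ are joined by a chain in $[z,z']$
whose steps lie in $G$ and add up to $\delta(z,z')$. To \emph{walk} between $z$ and $z'$ means to apply Lemma
\ref{lem:stab}(ii), or its mirror, at each step of such a chain.

\begin{lemma}
\label{lem:width}
\begin{enumerate}
\item[(i)] If $y,y'\in[x,z]$ and $\delta(x,y')-\delta(x,y)$ is deep, then $y\in[x,y']$.
\item[(ii)] For fixed $\lambda$, the number $n_{\lambda\mu}^{\lambda+\mu}$ is the same for all deep $\mu$. If $\lambda$ is
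deep as well, it equals a constant $m\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Walk from $z$ back to $y'$. If $y\in[x,v]$ for a point $v$ of the chain, then $\delta(y,v)=\delta(x,v)-\delta(x,y)$ is deep,
so the next step can be made. This proves (i). Now let $\delta(x,z)=\lambda+\mu$ with $\mu$ deep, and let $z\in[x,z']$. By
(i), $V_\lambda(x)\cap[x,z]=V_\lambda(x)\cap[x,z']$. This and its mirror give (ii).
\end{proof}

We shall find that $m=1$, but only at the end of the proof.

\subsection{The maximal boundary}
A sequence $(z_n)$ in $X$ is \emph{regular} if $\alpha_j(\delta(x,z_n))\to\infty$ for all $j$. By the mirror of Lemma
\ref{lem:stab}(i), this does not depend on $x$, and along a subsequence the limits
\[
h(x,y;\omega)=\lim_{n\to\infty}\big(\delta(x,z_n)-\delta(y,z_n)\big)
\]
exist for all $x,y\in X$. Let $\Omega$ be the set of all such limit functions, with the topology of pointwise convergence.
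It is compact and metrizable. We call its elements \emph{chambers at infinity}, or briefly chambers, and write
$z_n\to\omega$. We have $h(x,y;\omega)+h(y,z;\omega)=h(x,z;\omega)$ and $h(x,y;\omega)\leq\delta(x,y)$. Put
\[
V_\lambda(x,\omega)=\{y\in V_\lambda(x):h(x,y;\omega)=\lambda\}.
\]
This set equals $V_\lambda(x)\cap[x,z_n]$ for large $n$. Its cardinality is therefore positive, depends only on $\lambda$,
and equals $m$ for deep $\lambda$. If $y\in V_\lambda(x,\omega)$, then
$V_\mu(y,\omega)\subseteq V_{\lambda+\mu}(x,\omega)$. By the mirror of Lemma \ref{lem:stab}(ii),
\begin{equation}
\label{eq:local}
h(y,y';\omega)=\delta(y,z)-\delta(y',z)\qquad\text{for all } z\in V_\lambda(x,\omega),
\end{equation}
provided that $\lambda$ is sufficiently deep in terms of $\delta(x,y)$ and $\delta(x,y')$.

For $\delta(x,y)=\beta$, let $E_\beta=\{h(x,y;\omega):\omega\in\Omega\}$. A vector $\mu$ lies in $E_\beta$ exactly when
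$n_{\beta\lambda}^{\lambda+\mu}>0$ for arbitrarily deep $\lambda$. Thus $E_\beta$ depends only on $\beta$. It is finite, and
its largest element is $\beta$. Since $n_{\beta\lambda}^{\lambda+\mu}=n_{\lambda\beta}^{\lambda+\mu}$, it also contains
$\delta(u,y)-\delta(u,x)$ whenever $\delta(u,x)$ is sufficiently deep.

\section{Panel trees and the root system}
\label{sec:3}
From now on $\fa_+$ contains no line. In this section we look at $X$ from infinity, along a facet of the cone. We first
show that the resulting space is isotropic over a half-space. We then prove that it is a tree extended by a lattice, and
finally we read off the root system.

\subsection{Transversal spaces}
Fix $i\in I$, and put $Z_i=P\cap\ker\alpha_i$ and $\Lambda_i=\{\lambda\in P:\alpha_i(\lambda)\geq0\}$. The letter $\kappa$
will denote an element of $\Lambda\cap Z_i$. We call it \emph{large} if $\alpha_j(\kappa)$ is large for all $j\neq i$. The
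\emph{$i$-panel} $\sigma$ of $\omega\in\Omega$ is the family of sets $V_\kappa(x,\sigma)=V_\kappa(x,\omega)$, where
$x\in X$ and $\kappa\in\Lambda\cap Z_i$.

If $\kappa'$ is large in terms of $\kappa$ and $\delta(x,y)$, then
\begin{equation}
\label{eq:panel}
V_\kappa(x,\sigma)=V_\kappa(x)\cap[x,z]\qquad\text{for all } z\in V_{\kappa'}(y,\sigma).
\end{equation}
Indeed, let $z_n\to\omega$ with $n$ large. For $v\in[z,z_n]$ we have $\delta(y,v)=\kappa'+\delta(z,v)$. Hence
$\alpha_j(\delta(x',v))\geq N_0$ for all $j\neq i$ and $x'\in V_\kappa(x)$, and we can walk between $z$ and $z_n$.

We define
\[
\delta_\sigma(x,y)=\delta(x,y')-\kappa\in\Lambda_i,\qquad y'\in V_\kappa(y,\sigma),
\]
where $\kappa$ is large in terms of $\delta(x,y)$. By the mirror of Lemma \ref{lem:stab}(ii), the value does not change when
$y'$ is replaced by a successor, that is, by a point of $V_{\kappa'}(y',\sigma)$. By \eqref{eq:panel}, any two choices of
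$y'$ have a common successor. So $\delta_\sigma$ is well defined. We have $\delta_\sigma\leq\delta$, with
$\delta_\sigma(x,y)=\lambda$ for $y\in V_\lambda(x,\omega)$. By \eqref{eq:panel},
\begin{equation}
\label{eq:shift}
\delta_\sigma(x',y')=\delta_\sigma(x,y)+\kappa'-\kappa,\qquad x'\in V_\kappa(x,\sigma),\ y'\in V_{\kappa'}(y,\sigma).
\end{equation}
Take $y'\in V_\kappa(y,\sigma)$ with $\kappa$ large, and then $z'\in V_{\kappa'}(z,\sigma)$ with $\kappa'$ larger still. The
triangle inequality for $x,y',z'$ gives $\delta_\sigma(x,z)\leq\delta_\sigma(x,y)+\delta_\sigma(y,z)$.

Suppose that $\delta_\sigma(x,y)=0$, and let $y'$ be as above. Then $\delta(x,y')=\kappa$, and $y'\in[x,z]$ for all its
successors $z$. Hence $y'\in V_\kappa(x,\sigma)$ by \eqref{eq:panel}, and $\delta_\sigma(y,x)=0$ by \eqref{eq:shift}. Thus
$\delta_\sigma(x,y)=0$ is an equivalence relation, and $\delta_\sigma$ descends to the quotient $X_\sigma$.

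Every point lies in $V_\kappa(x,\sigma)$ for some $x$, since intervals can be extended backwards and spheres are finite.
Therefore \eqref{eq:shift} defines a free action of $Z_i$ on $X_\sigma$, with
\[
\delta_\sigma(x+\zeta,y+\zeta')=\delta_\sigma(x,y)+\zeta'-\zeta .
\]
In particular $\delta_\sigma$ maps onto $\Lambda_i$, and $x+\zeta$ is the only point at distance $\zeta$ from $x$.

\begin{proposition}
\label{prop:trans}
The space $(X_\sigma,\delta_\sigma)$ is isotropic over $\Lambda_i$. Its involution and its intersection numbers depend only
on $i$ and on the intersection numbers of $X$.
\end{proposition}

\begin{proof}
Let $B_\nu$ be the indicator kernel of $\delta_\sigma=\nu$ on $X_\sigma$. For $\zeta\in Z_i$ we have
$B_\zeta B_\nu=B_{\zeta+\nu}$. If $x,y\in X$ and $\delta_\sigma(x,y)=\nu$, then for large $\kappa$,
\[
\big|\{x'\in V_\beta(x):\delta_\sigma(x',y)=\mu\}\big|=n_{\beta,\mu+\kappa}^{\nu+\kappa}.
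\]
Denote this number by $b_{\beta\mu}^\nu$. For fixed $\beta$ and $\mu$, it is non-zero for only finitely many $\nu$, the
largest of which is $\beta+\mu$. The kernel $\hat A_\beta=\sum_\nu b_{\beta0}^\nu B_\nu$ counts the points of $V_\beta(x)$ in
the class of $y$. So it has finitely supported rows, and $\hat A_\beta B_\mu=\sum_\nu b_{\beta\mu}^\nu B_\nu$.

For $\lambda\in\Lambda_i$, choose $\kappa$ with $\lambda+\kappa\in\Lambda$ and put
$R_\lambda=B_{-\kappa}\hat A_{\lambda+\kappa}$. Then
\begin{equation}
\label{eq:tri}
R_\lambda=c_{\lambda\lambda}B_\lambda+\sum_{\nu<\lambda}c_{\lambda\nu}B_\nu,\qquad
R_\lambda B_\mu=\sum_\nu b_{\lambda+\kappa,\mu}^{\nu+\kappa}B_\nu .
\end{equation}
Here the sums are finite, the coefficients are non-negative and independent of $\sigma$, and $c_{\lambda\lambda}>0$. It
follows that spheres in $X_\sigma$ are finite.

Let $\delta_\sigma(x,y)=\nu$ and $\delta_\sigma(y,x)=\nu'$, and suppose that $\nu'+\kappa\in\Lambda$. The conditions
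$b_{\beta0}^{\nu-\kappa}>0$ and $b_{\beta^*0}^{\nu'+\kappa}>0$ are equivalent, since each says that
$\delta(x',y')=\beta$ for some $x'$ in the class $x+\kappa$ and some $y'$ in the class $y$. Hence $\nu'+\kappa$ is the least
$\beta^*$ with $b_{\beta0}^{\nu-\kappa}>0$. This holds for all large $\kappa$, so $\nu$ determines $\nu'$. This proves (I1).

For (I2), fix $\mu$ and two pairs of points at the same distance, possibly in the spaces of two different $i$-panels. Let
$D(\lambda)$ be the difference of the values of $B_\lambda B_\mu$ on these pairs. The function $D$ has finite support,
because $B_\mu$ has finitely supported columns. By \eqref{eq:tri}, $\sum_{\nu\leq\lambda}c_{\lambda\nu}D(\nu)=0$ for every
$\lambda$. So the support of $D$ has no least element, and $D=0$.

Finally, $B_{\lambda+\mu}$ occurs in $R_\lambda B_\mu$. By the triangle inequality it does not occur in $B_\nu B_\mu$ for
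$\nu<\lambda$. So it occurs in $B_\lambda B_\mu$, which proves (I3).
\end{proof}

\subsection{Green potentials and trees}
Let $Y=X_\sigma/Z_i$. The function $d=\alpha_i\circ\delta_\sigma$ descends to $Y$. There it satisfies (I1) and (I2) with
values in $\NN$, and every decomposition $d(x,z)=k+l$ is realized by an intermediate point. Its kernels commute, because
they are induced by the $B_\lambda$, to which Lemma \ref{lem:comm} applies. However, $\alpha_i$ need not respect the order.
So we do not know yet that $d$ satisfies the triangle inequality, nor that it is symmetric.

\begin{theorem}
\label{thm:tree}
The function $d$ is the graph distance of a tree of cliques on $Y$, with parameters $q_i,t_i\geq1$. There is
$\alpha_i^\vee\in P$, with $\alpha_i^\vee>0$ and $\alpha_i(\alpha_i^\vee)=2$, such that
\begin{equation}
\label{eq:defect}
\delta_\sigma(x,y)+\delta_\sigma(y,z)-\delta_\sigma(x,z)=\tfrac12\big(d(x,y)+d(y,z)-d(x,z)\big)\alpha_i^\vee .
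\end{equation}
If $t_i\geq2$, then $\alpha_i^\vee\in2P$. The data $q_i$, $t_i$ and $\alpha_i^\vee$ do not depend on $\sigma$.
\end{theorem}

\begin{proof}
Call the left-hand side of \eqref{eq:defect} a \emph{defect}. The main step is the following.

\begin{claim}
\label{clm:line}
All defects lie on one line through the origin of $\fa$.
\end{claim}

Fix $e\in P$ with $\alpha_i(e)=1$. In this proof the star denotes the involution of $X_\sigma$. Comparing the diagonal
entries of $B_eB_{e^*}=B_{e^*}B_e$, we see that $B_e$ and $B_{e^*}$ have the same row sum $k$. Let $\Delta=2k-B_e-B_{e^*}$.
On real functions on $Y$, it is the Laplacian of the Dirichlet form
\[
\calE(f,g)=\sum_{d(x,x')=1}\big(f(x)-f(x')\big)\big(g(x)-g(x')\big).
\]
The underlying graph is infinite and connected, and has bounded degree.

For $\ell\in\fa^*$ and $y\in X_\sigma$, put $L_y(x)=\ell(\delta_\sigma(y,x))$. By (I2), $\Delta L_y(x)$ depends only on
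$d(y,x)$. By the proof of Lemma \ref{lem:stab}, it is constant when $d(y,x)$ is large. So we can write
\[
\Delta L_y=\mathrm{const}+u_y,\qquad u_y(x)=u(d(y,x)),
\]
where $u$ has finite support and depends linearly on $\ell$. Assume that
\begin{equation}
\label{eq:zero}
\sum_{x\in Y}u_y(x)=0.
\end{equation}
This is a single linear condition on $\ell$. It therefore suffices to show that every such $\ell$ annihilates all defects.

Fix $y,y'\in X_\sigma$. The function $H=L_y-L_{y'}$ is $Z_i$-invariant, so it is a function on $Y$, and
$\Delta H=u_y-u_{y'}$. Its gradient has finite support. Indeed, let $\delta_\sigma(x,x')=e$ with $d(y,x)$ large, and choose
$v\in[y,x]$ with both $d(y,v)$ and $d(v,x)$ large. By Lemma \ref{lem:stab}(ii) and its mirror, $v$ lies in $[y,x']$,
$[y',x]$ and $[y',x']$. Hence $H(x)=H(v)=H(x')$.

Next we construct a Green potential of $u_y$. By \eqref{eq:zero}, the functional $f\mapsto\sum_xu_y(x)f(x)$ is continuous on
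the Hilbert space of functions of finite energy modulo constants. Apply the Riesz theorem in the closure of the finitely
supported functions of $d(y,\cdot\,)$. We obtain a function $g_y=g(d(y,\cdot\,))$ in this closure, with $g(0)=0$, and $g$ is
independent of $y$ by (I2). Since $\Delta g_y$ depends only on $d(y,\cdot\,)$, testing against indicators of spheres gives
$\Delta g_y=u_y$.

The function $F=H-g_y+g_{y'}$ is harmonic and has finite energy. It is thus orthogonal to $g_y$ and $g_{y'}$. Let $U$ be the
operator with kernel $u(d(x,x'))$. Since the gradient of $H$ has finite support, summation by parts gives
\[
\calE(F,F)=\calE(H,F)=\sum_{x\in Y}\Delta H(x)F(x)=UF(y)-UF(y').
\]
By \eqref{eq:zero}, $UF(x)=\sum_{x'}u(d(x,x'))(F(x')-F(x))$, so $UF\in\ell^2(Y)$. Moreover, $UF$ is harmonic because $U$
commutes with $\Delta$. By the maximum principle $UF=0$. Hence $F$ is constant.

Put $f(\lambda)=\ell(\lambda)-g(\alpha_i(\lambda))$. The equality $F(x)=F(y')$ reads
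\[
f(\delta_\sigma(y,x))=f(\delta_\sigma(y,y'))+f(\delta_\sigma(y',x)),
\]
and it holds for all triples. By (I3), $f$ is additive on $\Lambda_i$, so $g$ is linear. Since $g_y$ has finite energy,
$g=0$. Thus $\ell$ annihilates all defects, and Claim \ref{clm:line} is proved.

\smallskip
Taking $z=x$ shows that $\alpha_i^\vee=e+e^*$ is a defect, and $\alpha_i(\alpha_i^\vee)>0$. All defects are $\geq0$, so they
are non-negative rational multiples of $\alpha_i^\vee$. Applying $\alpha_i$ gives the triangle inequality for $d$. Hence
$(Y,d)$ is isotropic over $\NN$.

To see that $d$ is symmetric, let $l\geq1$ be the value of $d(y,x)$ when $d(x,y)=1$. Consider the homomorphism $S$ of Lemma
\ref{lem:comm} for $Y$. The exponents of $S(A_l)$ are the negatives of those of $S(A_1)$. So the least exponent of $S(A_1)$
is $-l$, and that of $S(A_l)$ is $-1$. But $A_l$ is a polynomial of degree $l$ in $A_1$. Therefore $l^2=1$.

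Thus $d$ is the graph distance of an infinite locally finite distance-regular graph, and Ivanov's theorem applies. We also
get $\alpha_i(\alpha_i^\vee)=2$, and \eqref{eq:defect} follows. If $t_i\geq2$, three points of a clique have defect
$\frac12\alpha_i^\vee$, which therefore lies in $P$. The last assertion follows from Proposition \ref{prop:trans}.
\end{proof}

Let $\mathbb{T}_\sigma$ be the following metric tree. If $t_i=1$, it is the graph $Y$. If $t_i\geq2$, each maximal clique is
replaced by a star with edges of length $\frac12$. The points of $Y$ have valency $q_i+1$, and the centers of the stars have
valency $t_i+1$. We use the same letter for a point of $X$ and its image in $\mathbb{T}_\sigma$. For an end $\xi$, let
$b_\xi(x,y)=\lim_{u\to\xi}(d(x,u)-d(y,u))$.

\begin{lemma}
\label{lem:ends}
The formula
\begin{equation}
\label{eq:ends}
h(x,y;\omega)=\delta_\sigma(x,y)-\tfrac12\big(d(x,y)-b_\xi(x,y)\big)\alpha_i^\vee
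\end{equation}
defines a bijection between the ends $\xi$ of $\mathbb{T}_\sigma$ and the chambers $\omega$ with $i$-panel $\sigma$. In
particular, $\alpha_i(h(x,y;\omega))=b_\xi(x,y)$.
\end{lemma}

\begin{proof}
By \eqref{eq:defect}, the right-hand side is the limit of $\delta_\sigma(x,u)-\delta_\sigma(y,u)$ as $u\to\xi$. Let $\omega$
have panel $\sigma$, and fix $o\in X$. By \eqref{eq:local}, $h(x,y;\omega)=\delta_\sigma(x,u)-\delta_\sigma(y,u)$ for
$u\in V_\lambda(o,\omega)$ with $\lambda$ sufficiently deep. Since $d(o,u)=\alpha_i(\lambda)$, such points accumulate at an
end, and \eqref{eq:ends} follows.

Conversely, let $u_n\to\xi$. Take $z_n\in V_{\kappa_n}(u_n,\sigma)$ with $\kappa_n$ growing fast enough. Then $(z_n)$ is
regular, and for all $x$ and $\kappa$ we eventually have $\delta(x,z_n)=\delta_\sigma(x,u_n)+\kappa_n$ and, by
\eqref{eq:panel}, $V_\kappa(x)\cap[x,z_n]=V_\kappa(x,\sigma)$. So $(z_n)$ converges to a chamber which has panel $\sigma$ and
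satisfies \eqref{eq:ends}. Distinct ends have distinct functions $b_\xi$.
\end{proof}

\subsection{The root system}
Let $r_i(\mu)=\mu-\alpha_i(\mu)\alpha_i^\vee$, and let $W$ be the group generated by the reflections $r_i$, $i\in I$.

\begin{proposition}
\label{prop:weyl}
Each set $E_\beta$ is $W$-invariant. The group $W$ is finite, and $\fa_+$ is a closed chamber for $W$.
\end{proposition}

\begin{proof}
The reflection $r_i$ changes the sign of $b_\xi(x,y)$ in \eqref{eq:ends}. The sequence of valencies along the segment from
$x$ to $y$ in $\mathbb{T}_\sigma$ is symmetric, so the set of values of $b_\xi(x,y)$ is symmetric too. Hence $E_\beta$ is
$W$-invariant. Since $E_\beta$ is finite and $\Lambda$ spans $\fa$, the group $W$ is finite.

Each $\beta\in\Lambda$ is the largest element of its orbit, so distinct points of $\Lambda$ are not conjugate. By scaling,
the same holds for rational points of $\fa_+$. Therefore no mirror of $W$ meets the interior of $\fa_+$. Since $\fa_+$ is
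bounded by mirrors, it is a chamber.
\end{proof}

As $\fa_+$ contains no line, the $\alpha_i$ form a basis of $\fa^*$, and the $r_i$ are the Coxeter generators of $W$. We
write $|w|$ for the length and $w_0$ for the longest element. The map $-w_0$ permutes the $\alpha_i$, so it preserves
deepness. Put
\[
\Phi=W\{\alpha_i:i\in I\}\cup W\{2\alpha_i:t_i\geq2\}.
\]
Its elements are integral on $P$ and its coroots lie in $P$. Thus $\Phi$ is a root system, and $P$ lies between its coroot
lattice $Q$ and its coweight lattice.

The hyperplanes $\{\gamma=k\}$, with $\gamma\in\Phi$ and $k\in\ZZ$, are the \emph{walls}. The closed half-spaces they bound
are the \emph{half-apartments}. The group $W_a=W\ltimes Q$ acts simply transitively on the closed alcoves. Let $C_0$ be the
alcove in $\fa_+$ containing $0$.

If $t_i\geq2$, then all $\alpha_j(\alpha_i^\vee)$ are even. In that case no bond of odd order meets the node $i$, and $r_i$
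is conjugate to no other generator. Consequently the walls parallel to $\ker\alpha_i$ are $\{\alpha_i=\tau\}$, with
$\tau\in\ZZ$ if $t_i=1$ and $\tau\in\frac12\ZZ$ if $t_i\geq2$. They match the vertices of a line in $\mathbb{T}_\sigma$.

\section{Flats and harmonic measures}
\label{sec:4}
In the first two subsections we construct the future apartments and describe how they branch. In the last two we use the
harmonic measure to define the relative position of two chambers at infinity as seen from a point of $X$.

\subsection{Flats}
\begin{definition}
A \emph{flat} is a pair $\varphi=(F,\pi)$, where $F\subseteq X$ and $\pi:F\to P$, such that every fiber of $\pi$ has $m$
points, and $\delta(y,y')=\pi(y')-\pi(y)$ whenever the right-hand side is deep.
\end{definition}

Let $\varphi$ be a flat and $y\in X$. By Lemma \ref{lem:stab}(ii) and its mirror, the vectors
\[
\pi^+(y)=\pi(z)-\delta(y,z),\qquad \pi^-(y)=\pi(u)+\delta(u,y)
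\]
do not depend on $z,u\in F$, provided that $\pi(z)$ and $-\pi(u)$ are sufficiently deep. In particular such points $z$
converge to a chamber $\omega^\varphi$, with $h(y,y';\omega^\varphi)=\pi^+(y')-\pi^+(y)$. The increments of both $\pi^+$ and
$\pi^-$ from $y$ to $y'$ lie in $E_{\delta(y,y')}$.

By the triangle inequality $\pi^+(y)\leq\pi^-(y)$, with equality exactly when $y\in[u,z]$. The interval $[u,z]$ has only $m$
points at distance $\delta(u,y)$ from $u$, and a fiber of $\pi$ accounts for all of them. Hence
\begin{equation}
\label{eq:flat}
F=\{y\in X:\pi^+(y)=\pi^-(y)\},\qquad \pi^\pm|_F=\pi .
\end{equation}
If $y\in F$ and $y'\in V_\lambda(y,\omega^\varphi)$, then $\pi^-(y')\leq\pi(y)+\lambda=\pi^+(y')$. Therefore
\begin{equation}
\label{eq:sector}
V_\lambda(y,\omega^\varphi)\subseteq\pi^{-1}(\pi(y)+\lambda),\qquad y\in F,\ \lambda\in\Lambda,
\end{equation}
with equality for deep $\lambda$.

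\begin{lemma}
\label{lem:W}
If $\varphi=(F,\pi)$ is a flat and $g\in W\ltimes P$, then $g\varphi=(F,g\circ\pi)$ is a flat.
\end{lemma}

\begin{proof}
It is enough to treat $g=r_i$. Let $\sigma$ be the $i$-panel of $\omega^\varphi$, and $\xi$ the corresponding end. Any two
points $y,y'\in F$ lie in sets $V_\lambda(u,\omega^\varphi)$ for a common $u\in F$. By \eqref{eq:ends}, they lie on the ray
from $u$ to $\xi$. Putting $v=\pi(y')-\pi(y)$, we obtain
\begin{equation}
\label{eq:line}
d(y,y')=|\alpha_i(v)|,\qquad
\delta_\sigma(y,y')=\begin{cases}v&\text{if }\alpha_i(v)\geq0,\\ r_iv&\text{if }\alpha_i(v)\leq0.\end{cases}
\end{equation}

Let $v_1,v_2\in P$ with $r_i(v_2-v_1)$ deep. Choose $y,y'\in F$ such that $r_i(v_1-\pi(y))$ and $r_i(\pi(y')-v_2)$ are deep.
Take $z\in V_\kappa(y',\sigma)$ with $\kappa$ large. By \eqref{eq:sector} and \eqref{eq:line}, $z\in F$ and
$\delta(y,z)=r_i(\pi(z)-\pi(y))$. For $p\in[y,z]$, Proposition \ref{prop:weyl} gives
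\[
r_i\big(\pi^\pm(p)-\pi(y)\big)\leq\delta(y,p),\qquad r_i\big(\pi(z)-\pi^\pm(p)\big)\leq\delta(p,z).
\]
The sum of these inequalities is an equality, so both are equalities. By \eqref{eq:flat}, $p\in F$ and
$r_i(\pi(p)-\pi(y))=\delta(y,p)$. For $k=1,2$, the $m$ points of $[y,z]$ at distance $r_i(v_k-\pi(y))$ from $y$ thus form
the fiber $\pi^{-1}(v_k)$. By Lemma \ref{lem:width}(i), the distance from any point of the first fiber to any point of the
second is $r_i(v_2-v_1)$.
\end{proof}

For $w\in W$, let $\omega_w^\varphi=\omega^{w^{-1}\varphi}$. This is the \emph{chamber of $\varphi$} in the direction
$w\fa_+$. For $y,y'\in F$ we have $h(y,y';\omega_w^\varphi)=w^{-1}(\pi(y')-\pi(y))$.

\begin{lemma}
\label{lem:exist}
Suppose that $x\in[u_n,z_n]$, and that $\delta(u_n,x)$ and $\delta(x,z_n)$ become arbitrarily deep. Then there is a flat
$\varphi$ through $x$ such that, along a subsequence, $z_n\to\omega^\varphi$ and $u_n\to\omega^\varphi_{w_0}$. Moreover,
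$\lambda^*=-w_0\lambda$ for every deep $\lambda$.
\end{lemma}

\begin{proof}
Define $\pi_n(y)=\delta(u_n,y)-\delta(u_n,x)$ on $[u_n,z_n]$. Fix $v\in P$, and choose $\lambda$ such that $\lambda$ and
$\lambda-v$ are deep. By Lemma \ref{lem:width}, for large $n$ the fiber $\pi_n^{-1}(v)$ has $m$ points, each at distance
$(\lambda-v)^*$ from a point of $V_\lambda(x)$. So these fibers stay in a finite set. Along a subsequence every fiber is
eventually constant, and by Lemma \ref{lem:width}(i) the limit is a flat $\varphi$.

In particular flats exist, and Lemma \ref{lem:W} with $g=w_0$ gives the formula for $\lambda^*$. For deep $\lambda$ and large
$n$, the fiber over $\lambda$ lies in $[x,z_n]$. The fiber over $-\lambda$ lies in $[u_n,x]$, and hence, by that formula, in
$[x,u_n]$. The mirror of Lemma \ref{lem:stab}(ii) now identifies the limits of $z_n$ and $u_n$.
\end{proof}

We record three consequences. First, for all $x$ and $\omega$ there is a flat $\varphi$ through $x$ with
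$\omega^\varphi=\omega$.

Second, the formula for $\lambda^*$ gives $\pi^-(y')-\pi^-(y)=w_0h(y,y';\omega_{w_0}^\varphi)$. By \eqref{eq:flat}, $F$ is the
set where $\pi^--\pi^+$ is least. So \emph{a flat is determined by $\omega^\varphi$ and $\omega_{w_0}^\varphi$, up to a
translation of $\pi$}.

Third, call $\omega$ and $\omega'$ \emph{opposite at $x$} if $\omega=\omega^\varphi$ and $\omega'=\omega_{w_0}^\varphi$ for a
flat $\varphi$ through $x$. This relation is symmetric. Let $z\in V_\lambda(x,\omega)$ and $z'\in V_{\lambda'}(x,\omega')$,
with $\lambda$ and $\lambda'$ deep. Then
\begin{equation}
\label{eq:opp}
\omega\text{ and }\omega'\text{ are opposite at }x\iff x\in[z',z].
\end{equation}
The direct implication follows from \eqref{eq:sector}. For the converse, walk $z$ and $z'$ out towards $\omega$ and $\omega'$
and apply Lemma \ref{lem:exist}. Note that opposition forces $h(x,z;\omega')=w_0\lambda$. Hence, in a flat through $x$, only
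$\omega^\varphi_{w_0}$ is opposite to $\omega^\varphi$ at $x$.

\subsection{Gluing along half-apartments}
By \eqref{eq:sector} and \eqref{eq:panel}, the chambers $\omega^\varphi$ and $\omega_{r_i}^\varphi$ have the same $i$-panel
$\sigma$. By \eqref{eq:line}, $F$ projects onto the integer points of the line in $\mathbb{T}_\sigma$ which runs from the end
of $\omega_{r_i}^\varphi$ to the end of $\omega^\varphi$. We parametrize this \emph{line of $\varphi$} by $\alpha_i\circ\pi$.

Let $D=\{\alpha_i\leq\tau\}$ be a half-apartment. We say that two flats $\varphi$ and $\varphi'$ are \emph{glued along $D$} if
their fibers coincide over some half-space $\{\alpha_i\leq\tau'\}$, and their lines coincide on $(-\infty,\tau]$. The first
condition implies that the two flats have the same chambers in all directions contained in $\{\alpha_i\leq0\}$. In particular
their lines lie in the same tree. For $g\in W_a$, we then also say that $g\varphi$ and $g\varphi'$ are glued along $gD$.

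The fibers of glued flats coincide over all of $D\cap P$. Indeed, let $x$ lie in a common fiber over $D$, and let
$y\in\pi^{-1}(D)$. Then $h(x,y;\omega^{\varphi'})=h(x,y;\omega^\varphi)$ by \eqref{eq:ends}, while
$\omega_{w_0}^{\varphi'}=\omega_{w_0}^\varphi$. So \eqref{eq:flat} applies.

\begin{lemma}
\label{lem:sundial}
Let $\omega'$ be a chamber with $i$-panel $\sigma$, other than $\omega^\varphi$ and $\omega_{r_i}^\varphi$. Suppose that its
end branches off the line of $\varphi$ at $\tau$. Let $D=\{\alpha_i\leq\tau\}$, let $D'=\{\alpha_i\geq\tau\}$, and let $s$ be
the reflection exchanging them. Then there are flats $\varphi_1$ and $\varphi_2$, glued to $\varphi$ along $D$ and $D'$
respectively, such that $\omega^{\varphi_1}=\omega^{s\varphi_2}=\omega'$. Moreover, $\varphi_1$ and $s\varphi_2$ are glued
along $D'$.
\end{lemma}

\begin{proof}
By \eqref{eq:ends}, $h(y,y';\omega')=\pi(y')-\pi(y)$ for $y,y'\in\pi^{-1}(D)$. Let $x\in\pi^{-1}(D)$, and let
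$z'\in V_\lambda(x,\omega_{w_0}^\varphi)$ with $\lambda$ deep. Then $h(z',x;\omega')=\delta(z',x)$. By \eqref{eq:opp},
$\omega'$ and $\omega_{w_0}^\varphi$ are opposite at $x$. Let $\varphi_1=(F_1,\pi_1)$ be the flat they determine, with
$\pi_1(x)=\pi(x)$. By \eqref{eq:flat}, it has the same fibers as $\varphi$ over $D$. Its line runs from the end of
$\omega_{r_i}^\varphi$ to that of $\omega'$. So it is glued to $\varphi$ along $D$. The same construction applied to
$s\varphi$ gives $s\varphi_2$.

Let $\bar x\in F$ satisfy $\pi(\bar x)=s\pi(x)$. By \eqref{eq:line} and \eqref{eq:ends}, $h(x,\bar x;\omega')=0$. By
\eqref{eq:local}, $V_\lambda(x,\omega')=V_\lambda(\bar x,\omega')$ for sufficiently deep $\lambda$. These sets are the fibers
of $\varphi_1$ and $s\varphi_2$ over $\pi(x)+\lambda$. Now let $\pi(x)$ run through a coset of $Z_i$. Then $\delta(x,\bar x)$
takes finitely many values, since $x$ and $\bar x$ are at fixed deep distances from a third point of $F$. So the required
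depth is uniform, and the fibers of $\varphi_1$ and $s\varphi_2$ coincide over a half-space $\{\alpha_i\geq\tau'\}$. Their
lines coincide on $[\tau,\infty)$.
\end{proof}

For the rest of this section we fix $x\in X$. The chambers with a given $i$-panel $\sigma$ fall into $q_i+1$
\emph{directions}, according to the edge by which their ends leave $x$ in $\mathbb{T}_\sigma$.

\begin{corollary}
\label{cor:dir}
Let $\varphi$ be a flat through $x$, and let $|ur_i|>|u|$. Suppose that $\omega'$ has the same $i$-panel as
$\omega_u^\varphi$ but a different direction. Then there is a flat $\varphi'$ through $x$ with
$\omega_{ur_i}^{\varphi'}=\omega'$, and with $\omega_v^{\varphi'}=\omega_v^\varphi$ for every initial segment $v$ of a reduced
word for $u$, including $v=1$ and $v=u$.
\end{corollary}

\begin{proof}
If $\omega'\neq\omega_{ur_i}^\varphi$, apply Lemma \ref{lem:sundial} to $u^{-1}\varphi$ and take $\varphi'=u\varphi_2$. The
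half-apartment $uD'$ contains $\pi(x)$, and the root $u\alpha_i$ is non-negative on each cone $v\fa_+$.
\end{proof}

\subsection{Harmonic measures}
For $z\in V_\lambda(x)$, let $\Omega(z)=\{\omega:z\in V_\lambda(x,\omega)\}$. This is a non-empty open and closed set. For
deep $\lambda$, these sets cover $\Omega$ exactly $m$ times. By \eqref{eq:local}, a locally constant function is constant on
each of them once $\lambda$ is sufficiently deep. Hence a finite measure on $\Omega$ is determined by the masses of the sets
$\Omega(z)$ with $\delta(x,z)$ deep.

Choose $z'$ uniformly in $V_\mu(x)$, and then any point of $\Omega(z')$. If $\mu-\lambda$ is deep, then by Lemma
\ref{lem:width}(i) this point lies in $\Omega(z)$ exactly when $z\in[x,z']$. Letting $\mu$ go deep to infinity, we obtain a
probability measure $\nu_x$ such that $\nu_x(\Omega(z))$ depends only on $\delta(x,z)$. It is the only probability measure with
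this property, and it has full support. We call it the \emph{harmonic measure}.

For $\omega$ with $i$-panel $\sigma$, let $\Pi_i(\omega,\cdot\,)$ be the probability measure on the ends of $\mathbb{T}_\sigma$
which gives equal mass to the shadows of all points of $Y$ at a given distance from $x$. By Lemma \ref{lem:ends}, we regard it
as a measure on $\Omega$.

\begin{lemma}
\label{lem:dis}
The measures $\Pi_i(\omega,\cdot\,)$ are the conditional measures of $\nu_x$ given the $i$-panel.
\end{lemma}

\begin{proof}
We must show that $\nu_x\Pi_i=\nu_x$. Let $z\in V_\lambda(x)$. By \eqref{eq:ends}, a chamber with panel $\sigma$ lies in
$\Omega(z)$ exactly when $\delta_\sigma(x,z)=\lambda$ and its end lies in the shadow of $z$. So $\Pi_i(\omega,\Omega(z))$ is a
constant depending on $\lambda$, multiplied by the indicator of the event $\delta_\sigma(x,z)=\lambda$.

By Proposition \ref{prop:trans}, this event is $\delta_\sigma(z,x)=\lambda'$, for a vector $\lambda'$ depending only on
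$\lambda$. Fix a large $\kappa$. The event says that $\delta(z,x')=\lambda'+\kappa$ for one, equivalently for every,
$x'\in V_\kappa(x,\omega)$. Its probability is thus proportional to the number of points $x'\in V_\kappa(x)$ with
$\delta(z,x')=\lambda'+\kappa$. By (I2), it depends only on $\lambda$.
\end{proof}

For a bounded Borel function $f$ on $\Omega$, define
\[
T_if(\omega)=(q_i+1)\int f(\omega')\,\Pi_i(\omega,{\rm d}\omega'),
\]
where the integral extends over the $q_i$ directions other than that of $\omega$. By Lemma \ref{lem:dis}, $T_i$ is
self-adjoint on $L^2(\nu_x)$. It preserves positivity, and $T_i1=q_i$. The function $T_if$ is constant on each direction of
each $i$-panel. If $f$ has this property too, then the value of $T_if$ on a direction is the sum of the values of $f$ on the
other directions. On such functions $(T_i-q_i)(T_i+1)=0$.

Let $\Opp(\omega)$ be the set of chambers opposite to $\omega$ at $x$. By \eqref{eq:opp}, the indicator $K(\omega,\omega')$ of
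opposition is locally constant. By \eqref{eq:opp} and (I2), $\nu_x(\Opp(\omega))$ is a positive constant.

\begin{proposition}
\label{prop:GK}
For every reduced word $w_0=r_{i_1}\cdots r_{i_M}$,
\[
\frac{T_{i_1}\cdots T_{i_M}f(\omega)}{q_{i_1}\cdots q_{i_M}}
=\frac{1}{\nu_x(\Opp(\omega))}\int_{\Opp(\omega)}f\,{\rm d}\nu_x .
\]
\end{proposition}

\begin{proof}
Let $\omega=\omega_0,\ldots,\omega_M$ be the Markov chain with transition operators $T_{i_k}/q_{i_k}$, and put
$u_k=r_{i_1}\cdots r_{i_k}$. By Corollary \ref{cor:dir}, for each trajectory there is a flat $\varphi$ through $x$ with
$\omega_k=\omega_{u_k}^\varphi$ for all $k$. In particular, $\omega_M\in\Opp(\omega)$.

Let $z\in V_\lambda(x)$ with $\lambda$ deep. By \eqref{eq:opp}, $\Omega(z)$ is either contained in $\Opp(\omega)$ or disjoint
from it. It suffices to show that, in the first case, the probability of $\omega_M\in\Omega(z)$ depends only on $\lambda$. In
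that case $h(x,z;\omega)=w_0\lambda$. Put $\mu_k=u_k^{-1}w_0\lambda$. By \eqref{eq:sector}, $\omega_M\in\Omega(z)$ if and only
if $h(x,z;\omega_k)=\mu_k$ for all $k$.

Suppose that this holds for $k-1$. Write $i=i_k$ and $n_k=-\alpha_i(\mu_{k-1})>0$, and work in the tree of the $i$-panel of
$\omega_{k-1}$. We have $d(x,z)\geq n_k$. If the inequality were strict, then by \eqref{eq:ends} the vector $\mu_{k-1}$ would
lie strictly between two elements of $E_\lambda$. This is impossible: the largest element $\lambda$ is an extreme point of
$E_\lambda$, and so are its $W$-conjugates. Thus $d(x,z)=n_k$, and $x$ lies between $z$ and the end of $\omega_{k-1}$. Now
$h(x,z;\omega_k)=\mu_k$ means that the end of $\omega_k$ lies in the shadow of $z$. This has conditional probability
$(q_it_i)^{-n_k}$, which does not depend on $z$.
\end{proof}

\subsection{The finite Hecke algebra}
Let $\calK$ be the real span of the functions $K(\omega,\cdot\,)$. It is the range of the integral operator with kernel $K$.
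It is finite dimensional, consists of locally constant functions, and contains the constants.

Every generator $r_i$ begins a reduced word for $w_0$. By Proposition \ref{prop:GK}, the functions in $\calK$ are therefore
constant on all directions. Deleting the first letter $r_i$ and appending a suitable $r_j$ gives another reduced word for
$w_0$. Hence $q_i^{-1}T_iK=q_j^{-1}KT_j$. So $T_i$ preserves $\calK$, and by the quadratic relation it is invertible there.

Two reduced words for the same element can be completed to reduced words for $w_0$ by a common suffix. It follows that the
operators $T_i/q_i$ satisfy the braid relations on $\calK$. The eigenvalues of $T_i/q_i$ on $\calK$ are $1$ and $-1/q_i$. The
second one does occur, because $K(\omega,\cdot\,)$ is not constant on the $i$-panel of an opposite chamber. If $r_ir_j$ has odd
order, then $T_i/q_i$ and $T_j/q_j$ are conjugate, so $q_i=q_j$.

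Thus the Hecke algebra of $W$ with parameters $q_i$ acts on $\calK$. For a reduced word $w=r_{i_1}\cdots r_{i_k}$, write
$T_w=T_{i_1}\cdots T_{i_k}$ and $q_w=q_{i_1}\cdots q_{i_k}$. Rescale $\nu_x$ so that $\nu_x(\Opp(\omega))=q_{w_0}$. Let $K_w$
be the locally constant kernel of the composition of $T_w$ with the orthogonal projection onto $\calK$. Then $K_{w_0}=K$, and
$K_1$ is the reproducing kernel of $\calK$.

\begin{theorem}
\label{thm:hecke}
Each kernel $K_w$ takes only the values $0$ and $1$. If $\varphi$ is a flat through $x$, then
$K_w(\omega^\varphi,\omega_u^\varphi)=1$ if and only if $u=w$.
\end{theorem}

\begin{proof}
Let $|wr_i|>|w|$ and $q=q_i$. Since $T_i$ is self-adjoint, $K_{wr_i}(\omega,\cdot\,)=T_iK_w(\omega,\cdot\,)$. Inverting $T_i$
gives
\begin{equation}
\label{eq:inv}
K_w(\omega,\omega')=\frac kq-K_{wr_i}(\omega,\omega'),
\end{equation}
where $k=k(\omega,\omega')$ is the sum of $K_{wr_i}(\omega,\cdot\,)$ over the $q+1$ directions of the $i$-panel of $\omega'$.

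\begin{claim}
\label{clm:flat}
For a flat $\varphi$ through $x$, the value $K_w(\omega^\varphi,\omega_u^\varphi)$ is $1$ if $u=w$, and $0$ otherwise.
\end{claim}

This holds for $w=w_0$, and we argue by descending induction on $|w|$. By Corollary \ref{cor:dir}, each direction of the
$i$-panel of $\omega_u^\varphi$ is represented in a flat through $x$ with the same chamber $\omega^\varphi$. One direction
appears in the shorter of the positions $u$ and $ur_i$, and $q$ directions appear in the longer one. So $k=q$ if
$u\in\{w,wr_i\}$, and $k=0$ otherwise. Now \eqref{eq:inv} proves the claim.

\smallskip
The coefficient of the identity in the expansion of $T_wT_{w^{-1}}$ in the Hecke algebra is $q_w$. By Claim \ref{clm:flat} with
$u=1$, the kernel of this product equals $q_w$ on the diagonal. Also $T_w1=q_w$. Hence, for every $\omega$,
\begin{equation}
\label{eq:moments}
\int K_w(\omega,\omega')^2\,\nu_x({\rm d}\omega')=q_w=\int K_w(\omega,\omega')\,\nu_x({\rm d}\omega').
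\end{equation}

We prove the first assertion by a second descending induction. Assume that $K_{wr_i}$ takes only the values $0$ and $1$, so
that $k$ is an integer between $0$ and $q+1$.

\begin{claim}
We have $k\leq q$.
\end{claim}

Otherwise there is an $i$-panel $\sigma$ for which the open set
\[
O=\{\omega:K_{wr_i}(\omega,\omega')=1\text{ for all }\omega'\text{ with panel }\sigma\}
\]
is non-empty. Write $w_0=vwr_i$, and define $T_v$ on all bounded Borel functions by a fixed reduced word. The integral of
$T_v\mathbf{1}_O$ is $q_v\nu_x(O)>0$, so $T_v\mathbf{1}_O(\eta)>0$ for some $\eta$. For every $\omega'$ with panel $\sigma$,
\[
K(\eta,\omega')=T_v\big(K_{wr_i}(\,\cdot\,,\omega')\big)(\eta)\geq T_v\mathbf{1}_O(\eta)>0 .
\]
So all these chambers are opposite to $\eta$ at $x$. But the flat determined by $\eta$ and one of them has a second chamber with
panel $\sigma$, and that one is not opposite to $\eta$. This proves the claim.

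\smallskip
By \eqref{eq:inv}, $K_w(\omega,\cdot\,)$ equals $k/q-1$ on $k$ directions of the panel and $k/q$ on the remaining $q+1-k$. The
sum of $K_w-K_w^2$ over the directions is therefore
\[
\frac{(q-1)\,k\,(k-q)}{q^2}\leq0 .
\]
By \eqref{eq:moments} and Lemma \ref{lem:dis}, this quantity has integral zero. Hence $k\in\{0,q\}$ for almost every $\omega'$;
when $q=1$ this already follows from $k\leq q$. By \eqref{eq:inv}, $K_w(\omega,\omega')\in\{0,1\}$ for almost every $\omega'$.
Since $K_w$ is locally constant and $\nu_x$ has full support, this holds for every $\omega'$.
\end{proof}

Write $\omega\approx\omega'$ if $f(\omega)=f(\omega')$ for all $f\in\calK$. This holds for chambers in the same direction of a
panel. It also holds if $K_1(\omega,\omega')=1$, because then $K_1(\omega,\cdot\,)-K_1(\omega',\cdot\,)$ has norm zero.

\begin{corollary}
\label{cor:germ}
Let $\varphi$ and $\varphi'$ be glued along a half-apartment containing $C_0$, and let $x$ lie in their common fiber over $0$.
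Then $\omega^\varphi\approx\omega^{\varphi'}$.
\end{corollary}

\begin{proof}
There is $w\in W$ such that $w^{-1}\varphi$ and $w^{-1}\varphi'$ are glued along some $\{\alpha_i\leq\tau\}$. Put
$\gamma=w\alpha_i$. If $\gamma$ is a negative root, then $\omega^\varphi=\omega^{\varphi'}$. Otherwise $\tau>0$, so
$\omega_w^\varphi$ and $\omega_w^{\varphi'}$ lie in the same direction of their $i$-panel. Thus
$\omega_w^\varphi\approx\omega_w^{\varphi'}$.

The cones $w\fa_+$ and $\fa_+$ are joined by a gallery of cones $v\fa_+\subseteq\{\gamma\geq0\}$. It suffices to show, for such
$v$ and any $j$, that $\omega_v^\varphi\approx\omega_v^{\varphi'}$ implies $\omega_{vr_j}^\varphi\approx\omega_{vr_j}^{\varphi'}$.
By Theorem \ref{thm:hecke},
\[
K_{r_j}\big(\omega_{vr_j}^\varphi,\omega_v^{\varphi'}\big)=K_{r_j}\big(\omega_{vr_j}^\varphi,\omega_v^\varphi\big)=1 .
\]
Hence some chamber $\omega''$ on the $j$-panel of $\omega_v^{\varphi'}$ satisfies $K_1(\omega_{vr_j}^\varphi,\omega'')=1$, so
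that $\omega''\approx\omega_{vr_j}^\varphi$.

The two flats have the same chamber $\eta$ in the direction $-v\fa_+$. It is opposite to $\omega_v^{\varphi'}$, and
$K(\eta,\omega'')=K(\eta,\omega_{vr_j}^\varphi)=0$. By Corollary \ref{cor:dir}, the only direction of this panel which is not
opposite to $\eta$ is that of $\omega_{vr_j}^{\varphi'}$. Therefore $\omega''\approx\omega_{vr_j}^{\varphi'}$.
\end{proof}

\section{Affine buildings}
\label{sec:5}
We now fill in the alcoves. The functions $h(o,\cdot\,;\omega)$ are extended from the lattice points of a flat to the whole of
$\fa$, and these extensions serve as coordinates on the building.

\subsection{Retractions}
Fix $o\in X$. Fix also a class $\Omega_0$ of the equivalence relation on $\Omega$ generated by having a common panel. By
\eqref{eq:ends}, the coset $h(o,y;\omega)+Q$ is the same for all $\omega\in\Omega_0$. From now on we consider only those flats
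whose chambers lie in $\Omega_0$ and which satisfy $\pi(y)\in h(o,y;\omega)+Q$. This family is stable under $W_a$ and under
gluing, and it covers $X$.

Let $\varphi$ be a flat, $C$ an alcove and $\omega\in\Omega_0$. By repeated use of Lemma \ref{lem:sundial}, there is a chain of
flats from $\varphi$ to a flat $\varphi'=(F',\pi')$ with $\omega=\omega_w^{\varphi'}$ for some $w$, in which consecutive flats
are glued along half-apartments containing $C$. There is a unique $g\in W_a$ such that $h(o,y;\omega)=g\pi'(y)$ on $F'$. Its
linear part is $w^{-1}$. We set $\rho_\omega^\varphi=g$ on $C$.

\begin{proposition}
\label{prop:retr}
This defines a continuous map $\rho_\omega^\varphi:\fa\to\fa$, independent of all choices.
\end{proposition}

\begin{proof}
The construction is $W_a$-equivariant, so for independence we may take $C=C_0$. The fiber over $0$ does not change along the
chain. Let $x$ be a point of it. Then $g(0)=h(o,x;\omega)$. By Corollary \ref{cor:germ},
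$\omega^{\varphi'}\approx\omega^\varphi$. By Theorem \ref{thm:hecke}, $w$ is the only element with
$K_w(\omega^\varphi,\omega)=1$. So $g$ does not depend on the chain.

For continuity, we use induction on the least number of steps across panels that lead from a chamber of $\varphi$ to $\omega$.
If this number is zero, $\rho_\omega^\varphi$ is a single element of $W_a$. Otherwise we may assume that the first step leads
from $\omega^\varphi$ to a chamber $\omega'$ as in Lemma \ref{lem:sundial}. The maps $\rho_\omega^{\varphi_1}$ and
$\rho_\omega^{\varphi_2}$ are continuous by induction. They agree with $\rho_\omega^\varphi$ on the alcoves of $D$ and of $D'$,
respectively. On $D'$ we have $\rho_\omega^{\varphi_1}=\rho_\omega^{s\varphi_2}=\rho_\omega^{\varphi_2}\circ s$. So the two maps
agree on the wall $D\cap D'$.
\end{proof}

For $a\in\fa$, put
\[
\varphi[a]=\big(\rho_\omega^\varphi(a):\omega\in\Omega_0\big)\in\fa^{\Omega_0}.
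\]
We say that $\varphi$ and $\psi$ \emph{agree at $a$} if $\varphi[a]=\psi[a]$. Flats glued along $D$ agree on $D$, and
$(g\varphi)[ga]=\varphi[a]$ for $g\in W_a$. Fix a $W$-invariant Euclidean norm on $\fa$. Each $\rho_\omega^\varphi$ is continuous
and is an isometry on each alcove, and for $\omega=\omega^\varphi$ it is a translation. Hence
\begin{equation}
\label{eq:isom}
|a-b|=\max_{\omega\in\Omega_0}\big|\rho_\omega^\varphi(a)-\rho_\omega^\varphi(b)\big| .
\end{equation}

\begin{lemma}
\label{lem:common}
Suppose that $\omega^\varphi=\omega^\psi=\omega$ and $\rho_\omega^\varphi=\rho_\omega^\psi$. Let $R$ be the set of points at
which $\varphi$ and $\psi$ agree.
\begin{enumerate}
\item[(i)] Let $i\in I$ and $\omega'=\omega_{r_i}^\psi$. There is a flat $\chi$ with $\omega^\chi=\omega$,
$\omega_{r_i}^\chi=\omega'$, $\rho_\omega^\chi=\rho_\omega^\psi$ and $\rho_{\omega'}^\chi=\rho_{\omega'}^\psi$. Either
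$\chi=\varphi$, or $\chi$ is glued to $\varphi$ along a half-apartment $\{\alpha_i\geq\tau\}$ containing $R$.
\item[(ii)] The set $R$ is non-empty, and $R+\fa_+=R$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\omega'=\omega_{r_i}^\varphi$, take $\chi=\varphi$. Otherwise take $\chi=\varphi_2$ from Lemma \ref{lem:sundial}. Let $y$ and
$y'$ be points of $\chi$ and $\psi$ with the same coordinate. Then $h(y,y';\omega)=0$, and both points project to the line
joining the ends of $\omega$ and $\omega'$. So $d(y,y')=0$, and \eqref{eq:ends} gives $h(y,y';\omega')=0$. Thus
$\rho_{\omega'}^\chi=\rho_{\omega'}^\psi$.

In the second case, $\rho_{\omega'}^{\varphi_1}$ and $\rho_{\omega'}^{s\varphi_2}$ are elements of $W_a$ which coincide on $D'$,
so they are equal. On $D$ we therefore have
\[
\rho_{\omega'}^\varphi=\rho_{\omega'}^{\varphi_1}=\rho_{\omega'}^{\chi}\circ s=\rho_{\omega'}^\psi\circ s .
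\]
Hence every point of $R\cap D$ is fixed by $s$, that is, $R\subseteq D'$. This proves (i).

Take a reduced word for $w_0$, and let $u_k$ be its initial segments. Put $\chi_0=\varphi$, and obtain $u_{k-1}^{-1}\chi_k$ by
applying (i) to $u_{k-1}^{-1}\chi_{k-1}$ and $u_{k-1}^{-1}\psi$. Then $\chi_k$ agrees with $\chi_{k-1}$ on a set $D_k$, which is
either $\fa$ or $\{\gamma_k\geq\tau_k\}$ for a positive root $\gamma_k$. Inductively $R\subseteq D_k$ and
$\omega^{\chi_k}=\omega$. The last flat $\chi_M$ has the same chambers as $\psi$ in the directions $\pm\fa_+$, and the same map
$\rho_\omega$. So $\chi_M=\psi$. It follows that $R=\bigcap_kD_k$, which proves (ii).
\end{proof}

\begin{lemma}
\label{lem:exchange}
Suppose that $\varphi$ and $\psi$ agree on a codimension one face $\mathfrak{f}$ of an alcove $C$. Let $D$ be a half-apartment
bounded by the wall of $\mathfrak{f}$, and let $s$ be the reflection in that wall. Then there is a flat $\chi$ which agrees with
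$\varphi$ on $D$, and such that $\chi$ or $s\chi$ agrees with $\psi$ on $C$.
\end{lemma}

\begin{proof}
We may assume that $D=\{\alpha_i\geq\tau\}$. Let $\omega=\omega^\varphi$. Without changing $\psi[\,\cdot\,]$ on $C$, we may
assume that $\omega$ is a chamber of $\psi$. The elements $\rho_\omega^\varphi$ and $\rho_\omega^\psi$ of $W_a$ coincide on
$\mathfrak{f}$, so they are equal or differ by $s$. After replacing $(\psi,C)$ by $(s\psi,sC)$ if necessary, they are equal, and
then $\omega^\psi=\omega$.

Let $\chi$ be given by Lemma \ref{lem:common}(i). Since $\mathfrak{f}\subseteq R$, the flat $\chi$ agrees with $\varphi$ on $D$,
and hence with $\psi$ on $\mathfrak{f}$. Apply Lemma \ref{lem:common}(ii) to the pairs $(\chi,\psi)$ and $(r_i\chi,r_i\psi)$. It
shows that $\chi$ and $\psi$ agree on $\mathfrak{f}+\fa_+$ and on $\mathfrak{f}+r_i\fa_+$. One of these sets contains an open
subset of $C$. Both maps are affine on $C$, so they agree on $C$.
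\end{proof}

\subsection{Proofs of the main theorems}
We use the following definition \cite[Definition 5.1]{AB}. A building of type $W_a$ is a non-empty set $\mathcal{C}$ with a map
$\mathbf{w}:\mathcal{C}\times\mathcal{C}\to W_a$ satisfying three conditions, in which $s$ denotes any Coxeter generator.
\begin{enumerate}
\item[(B1)] We have $\mathbf{w}(c,c')=1$ if and only if $c=c'$.
\item[(B2)] If $\mathbf{w}(c,c')=g$ and $\mathbf{w}(c',c'')=s$, then $\mathbf{w}(c,c'')\in\{g,gs\}$, and it equals $gs$ when
$|gs|>|g|$.
\item[(B3)] If $\mathbf{w}(c,c')=g$, there is $c''$ with $\mathbf{w}(c',c'')=s$ and $\mathbf{w}(c,c'')=gs$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The root system was constructed in Section \ref{sec:3}. Let $\mathcal{C}$ be the set of restrictions to $C_0$ of the maps
$\varphi[\,\cdot\,]$. Say that $c\in\mathcal{C}$ \emph{lies in $\varphi$ at $g\in W_a$} if $c(a)=\varphi[ga]$ for all $a\in C_0$.
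If $c$ and $c'$ lie in one flat at $g$ and $g'$, put $\mathbf{w}(c,c')=g^{-1}g'$. By \eqref{eq:isom}, $c$ and $c'$ determine
$|a-g^{-1}g'b|$ for all $a,b\in C_0$. Hence $\mathbf{w}(c,c')$ does not depend on the flat.

\begin{claim}
The pair $(\mathcal{C},\mathbf{w})$ is a building.
\end{claim}

Call $c$ and $c'$ adjacent if $\mathbf{w}(c,c')$ is defined and is a generator. Given flats $\varphi$ and $\psi$, there is a flat
which agrees with $\psi$ on an alcove and has $\omega^\varphi$ among its chambers. After a change of coordinates in $W_a$, Lemma
\ref{lem:common}(ii) shows that it agrees with $\varphi$ on an alcove too. So any two elements of $\mathcal{C}$ are joined by a
sequence of adjacent ones.

Suppose that $c$ and $c'$ lie in $\varphi$ at $1$ and $g$, and that $\mathbf{w}(c',c'')=s$. Apply Lemma \ref{lem:exchange} to the
face $gC_0\cap gsC_0$, taking for $D$ the half-apartment that contains $C_0$. We obtain a flat in which $c$ lies at $1$, and $c''$
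lies at $g$ or $gs$. If $|gs|>|g|$, then $gC_0\subseteq D$. In that case $c'$ lies at $g$ in the new flat, and so $c''$ lies at
$gs$. By induction any two elements of $\mathcal{C}$ lie in a common flat, and (B2) holds. Conditions (B1) and (B3) are checked
inside one flat. This proves the claim.

\smallskip
The flats give apartments, and any two points of the building lie in one of them. By \eqref{eq:isom}, the geometric realization
is therefore identified with the union of the sets $\varphi[\fa]$. Under this identification $V_P$ is the union of the sets
$\varphi[P]$.

\begin{claim}
Let $\mathfrak{f}$ be a codimension one face of an alcove, lying in the wall $\{\alpha_i=\tau\}$. The number of elements of
$\mathcal{C}$ whose image contains $\varphi[\mathfrak{f}]$ is $q_i+1$ if $\tau\in\ZZ$, and $t_i+1$ otherwise.
\end{claim}

One of them is the alcove of $\varphi$ on the side $\{\alpha_i\geq\tau\}$. By the proof of Lemma \ref{lem:exchange}, each of the
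others lies on the opposite side in a flat glued to $\varphi$ along $\{\alpha_i\geq\tau\}$. The line of such a flat leaves the ray
$[\tau,\infty)$ by one of the remaining edges of $\mathbb{T}_\sigma$ at $\tau$, and by Lemma \ref{lem:sundial} every such edge
occurs.

If two of these flats use the same edge, they are glued along a larger half-apartment, so they give the same element of
$\mathcal{C}$. If they use different edges, apply Lemma \ref{lem:sundial} to the first flat and the chamber of the second in the
direction $r_i\fa_+$. Then $\varphi_2$ is the second flat, since a flat is determined by two opposite chambers. The two elements
of $\mathcal{C}$ are distinct alcoves of $\varphi_1$. So the number in question is the valency of $\mathbb{T}_\sigma$ at $\tau$,
as claimed.

\smallskip
The answer does not depend on $\varphi$, and every wall is $W$-conjugate to one of this form. Thus the building is locally finite
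and regular. By Proposition \ref{prop:trans} and Theorem \ref{thm:tree}, its type and its parameters depend only on the
intersection numbers.

It remains to identify $X$. Put $\iota(y)=(h(o,y;\omega):\omega\in\Omega_0)$. If $y$ lies in the flat $\varphi=(F,\pi)$, then
$\iota(y)=\varphi[\pi(y)]$, because gluing preserves the fibers over the half-apartment. Hence $\iota$ maps $X$ onto $V_P$. By
\eqref{eq:flat}, if $\iota(y')=\iota(y)$ then $y'\in F$ and $\pi(y')=\pi(y)$. In particular, any two points of $X$ lie in a common
flat.

Suppose that $\iota(y)=\iota(y')$, and fix a deep $\lambda$. Choose $z$ such that $y'\in[y,z]$ and
$\alpha_j(\delta(y',z))\geq N(\lambda)$ for all $j$. There is a flat containing $y$, $y'$ and $z$, with $\pi(z)-\pi(y)\in\Lambda$.
Take $z'$ in this flat with $\pi(z')=\pi(z)+\lambda$. By the definition of a flat, $\delta(z,z')=\lambda$ and
$\delta(y,z')=\delta(y',z')$. By Lemma \ref{lem:stab}(ii), $y'\in[y,z']$. Therefore $\delta(y,y')=0$. So $\iota$ is a bijection,
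and $m=1$.

Finally, let $y,y'\in X$, and choose a flat containing both with $\mu=\pi(y')-\pi(y)\in\Lambda$. Then $\mu$ is their vector
distance in the building. By \eqref{eq:sector}, the non-empty set $V_\mu(y,\omega^\varphi)$ equals $\{y'\}$. Hence
$\delta(y,y')=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Conditions (I1) and (I2) are the axioms of an association scheme with finite valencies. The polynomials representing the
$A_\lambda$ form a triangular basis of the polynomial ring. So $A_\lambda A_\mu$ is a non-zero multiple of $A_{\lambda+\mu}$ plus
lower terms, which is (I3). The monomial order extends to $P=\ZZ^r$, and Theorem \ref{thm:A} applies. The simple roots $\alpha_i$
are the coordinate functions. Hence $P$ is the whole coweight lattice, and $V_P$ is the set of all good vertices.
\end{proof}

\end{document}
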